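\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{ex}[theorem]{Example}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\def\ep{\epsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\K{\mathbb{K}}
\def\Ham{{\rm Ham}}
\def\Cont{{\rm Cont}}
\def\Heis{{\rm Heis}}
\def\id{{\rm id}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fo}{\mathfrak{o}}

\begin{document}

\title[Exact coisotropic submanifolds]{Exact coisotropic submanifolds in symplectic and contact topology}
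\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper we show that Gromov's theorem on the non-existence of closed exact Lagrangian submanifolds of $\R^{2n}$ does not extend to coisotropic submanifolds. For all large $n$ we construct a closed coisotropic submanifold of $\R^{2n}$, of dimension $n+2$, on which the Liouville form is exact along the characteristic foliation. This answers a question of Ginzburg in \cite{Gin07}. Such a submanifold is Hamiltonian isotopic to each of its rescalings. Moreover, it lifts to a closed contact coisotropic submanifold of $\R^{2n+1}$ without Reeb chords. When the lift is placed in a small Darboux ball of a closed contact manifold, the Shelukhin-Chekanov-Hofer pseudo-metric of \cite{RZ20} vanishes identically on its orbit. The proof combines a surgery on arithmetic foliations with a way of turning vanishing cycles into Hamiltonian isotopies of small energy.
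\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

Two basic rigidity results hold for a closed Lagrangian submanifold of $\R^{2n}$. It is not exact, by Gromov \cite{Gro85}, and Hofer's norm induces a genuine metric on its orbit, by Chekanov \cite{Che00}. Ginzburg \cite{Gin07} proposed extending Lagrangian rigidity to coisotropic submanifolds. Usher \cite{Ush14} pursued this for Chekanov's theorem, and Rosen-Zhang \cite{RZ20} carried it over to contact topology. Here we consider Gromov's theorem. Recall that a coisotropic submanifold $N$ has a characteristic foliation $\cF$, tangent to $TN^{\perp_\omega}\subset TN$.

\begin{dfn} (Section 1.2 in \cite{Gin07}) \label{dfn-exact}
A coisotropic submanifold $N$ of $(\R^{2n},\omega=d\lambda_0)$ is called {\it exact} if there is a function $S\in C^\infty(N)$ such that $\lambda_0|_N-dS$ vanishes on $T\cF$. Equivalently, the {\it coisotropic Liouville class} $[\lambda_0|_{\cF}]\in H^1_{dR}(\cF)$ is zero.
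\end{dfn}

Question 1.6 in \cite{Gin07} asks whether the Liouville class of a closed displaceable coisotropic submanifold is always non-zero. In $\R^{2n}$ this is known for Lagrangian submanifolds, for hypersurfaces, when $\cF$ is a fibration (see Section 1.2 in \cite{Gin07}), and when $N$ is stable \cite{Bol98,Gin07}. Our main result is that the answer in general is negative.

\begin{theorem}\label{main}
For every $m\geq 2$ there exists $n_0$ such that, for every $n\geq n_0$, the standard $\R^{2n}$ contains a closed connected exact coisotropic submanifold $N$ of dimension $n+m$. Moreover, $S$ can be chosen so that the $1$-form $\lambda_0|_N-dS$ has no zeros.
\end{theorem}

\begin{remark}
Gromov's theorem is known to fail if one gives up control at infinity. There are closed exact Lagrangian submanifolds in certain symplectizations \cite{Mul90,Mur13}, and there are exact Lagrangian caps with a loose concave end \cite{EM13}. In Theorem \ref{main} the ambient space is standard, and the submanifold is smooth, embedded and closed. The number $n_0$ given by the proof is large, and we do not try to optimize it.
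\end{remark}

A closed exact coisotropic submanifold has no symplectic size at all.

\begin{cor}\label{squeeze}
Let $N\subset\R^{2n}$ be as in Theorem \ref{main}. Then
\begin{itemize}
\item[(1)] $N$ is invariant under the flow of a Liouville vector field which is radial outside a compact set.
\item[(2)] For every $c>0$, a compactly supported Hamiltonian diffeomorphism maps $N$ onto $c\cdot N$.
\item[(3)] Every non-empty compact connected subset of $\R^{2n}$ is a Hausdorff limit of Hamiltonian images of $N$.
\end{itemize}
\end{cor}

Now let $(M,\xi=\ker\alpha)$ be a contact manifold. A submanifold $Y$ is {\it contact} coisotropic if $(TY\cap\xi)^{\perp_{d\alpha}}\subset TY\cap\xi$ at every point \cite{Hua15}. For $M$ closed, Shelukhin's norm $||\phi||_\alpha$ is the infimum of $\int_0^1\max|H_t|\,dt$ over the contact Hamiltonians generating $\phi\in\Cont_0(M,\xi)$, see \cite{She17}. Rosen and Zhang introduced the pseudo-metric
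\[ \delta_\alpha(Y_1,Y_2)=\inf\{||\phi||_\alpha \,|\, \phi(Y_1)=Y_2\} \]
on the orbit of $Y$, and proved that it can be non-degenerate only if $Y$ is contact coisotropic (Proposition 8.6 in \cite{RZ20}). They conjectured non-degeneracy for closed Legendrian submanifolds, and Dimitroglou Rizell-Sullivan \cite{DRS24} proved this in all closed contact manifolds. Also recall that every closed Legendrian submanifold of $(\R^{2n+1},dz+\lambda_0)$ has a Reeb chord, which is another form of Gromov's theorem. Neither statement extends to contact coisotropic submanifolds.

\begin{theorem}\label{contact}
Let $m$ and $n$ be as in Theorem \ref{main}. There is a closed connected contact coisotropic submanifold $Y$ of $(\R^{2n+1},dz+\lambda_0)$, of dimension $n+m$ and transverse to the contact structure, with the following properties.
\begin{itemize}
\item[(1)] $Y$ is nowhere tangent to the Reeb vector field, and meets each Reeb orbit at most once.
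\item[(2)] Every closed connected contact manifold $(M^{2n+1},\ker\alpha)$ contains a copy of $Y$, in a Darboux chart, on whose orbit $\delta_\alpha\equiv0$.
\end{itemize}
\end{theorem}

There are two difficulties in proving Theorem \ref{main}. The first one is intrinsic. The flow in Corollary \ref{squeeze} (1) expands the transverse symplectic form of $\cF$ on a closed manifold, so $\cF$ has to be self-similar. We call such an abstract foliation a {\it Liouville foliation} (Definition \ref{dfn-liou}). The familiar closed examples come from Anosov systems, such as the skeleta of the Liouville domains in \cite{McD91,Mit95,Hua20}. The second difficulty is that $\cF$ must be complicated enough to defeat Gromov's argument.

In Section \ref{sec-flex} we write down an explicit open foliation which has a very large holonomy group and two vanishing cycles in the sense of Novikov \cite{Nov65}. We call a foliation {\it flexible} if it contains a thickening of this model which meets every leaf (Definition \ref{dfn-flex}). The two difficulties are resolved by the next two propositions.

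\begin{prop}\label{exist}
There is a closed connected flexible Liouville foliation $(N,\lambda)$ such that $\lambda$ has no zeros, $TN$ is stably trivial, and the symplectic vector bundle $TN/T\cF$ is trivial.
\end{prop}

\begin{prop}\label{soft}
Let $N$ be a closed coisotropic submanifold of a symplectic manifold $(W,\omega)$, and suppose $(N,\omega|_N)$ is flexible. Then the isotopies generated by Hamiltonians vanishing on $N$ are dense in $\widetilde{\Ham}_c(W)$ with respect to Hofer's pseudo-norm.
\end{prop}

They are proved in Sections \ref{sec-flex} and \ref{sec-soft}. In Section \ref{sec-main} we deduce Theorem \ref{main} from them, using Polterovich's suspension of Hamiltonian loops and a version of Gromov's figure-eight trick.

\section{Preliminaries and notations}\label{sec-prelim}

\subsection{Hamiltonian isotopies}
Our convention is $i_{X_H}\omega=-dH$, and cotangent bundles carry the form $d(p\,dq)$. If $H_t$ and $K_t$ generate $\phi_t$ and $\psi_t$, then $\phi_t\psi_t$ and $\phi_t\psi_t^{-1}$ are generated, respectively, by
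\begin{equation}\label{eq-comp}
H_t+K_t\circ\phi_t^{-1}\quad\text{and}\quad H_t-K_t\circ\psi_t\phi_t^{-1}.
\end{equation}
We write $\widetilde{\Ham}_c(W)$ for the group of compactly supported Hamiltonian isotopies modulo homotopy with fixed endpoints. Hofer's pseudo-norm $||\phi||$ is the infimum of $\int_0^1\max|H_t|\,dt$ over the isotopies in the class $\phi$. It is conjugation invariant. If $||\phi||<\ep$, then after a change of time $\phi$ is generated by a Hamiltonian with $|H_t|<\ep$ for all $t$.

Let $\phi_{t,s}$ be a smooth family generated by $H_{t,s}$ in the variable $t$ and by $G_{t,s}$ in the variable $s$. Banyaga's identity (see Section 6.1 in \cite{Pol01}) can be written in either of the forms
\begin{equation}\label{eq-two}
\partial_s(H\circ\phi)=(\partial_tG)\circ\phi,\qquad \partial_t(G\circ\phi)=(\partial_sH)\circ\phi .
\end{equation}
In general it holds up to a locally constant function. This function will always be zero for us, since our Hamiltonians are either compactly supported in an open manifold or homogeneous on a symplectization.

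The {\it suspension} of a path $\phi_t$ generated by $H_t$ is the map
\[ S[\phi](x,t,\theta)=\big(\phi_t(x),\,t,\,\theta-H_t(\phi_t(x))\big). \]
Here $\theta$ lies in $\R$ or in $\R/a\Z$, and the symplectic form is $\omega+d\theta\wedge dt$. By \eqref{eq-comp}, $S[\phi\psi]=S[\phi]S[\psi]$. By \eqref{eq-two},
\begin{equation}\label{eq-susp}
\text{the path } s\mapsto S[\phi_{\cdot,s}] \text{ is generated by } (x,t,\theta)\mapsto G_{t,s}(x).
\end{equation}

\subsection{Presymplectic manifolds}
A presymplectic form is a closed $2$-form of constant rank, and its kernel defines a foliation $\cF$. We use Gotay's theorem \cite{Got82}: a presymplectic manifold $(N,\omega)$ embeds as a coisotropic submanifold, and any two such embeddings are related by a symplectomorphism of neighborhoods. One model is a neighborhood $W$ of the zero section of $T^*\cF$. Its form is the pull-back of $\omega$ plus the differential of a $1$-form which vanishes along $N$. Hence every primitive of $\omega$ on $N$ extends to a primitive on $W$. As a symplectic vector bundle,
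\begin{equation}\label{eq-TW}
TW|_N\simeq (T\cF\otimes\mathbb C)\oplus TN/T\cF .
\end{equation}

\subsection{The Heisenberg manifold}\label{ss-heis}
For a commutative ring $R$, let $\Heis(R)$ be $R^3$ with the product
\[ (a,b,c)\cdot(q,p,z)=(a+q,\,b+p,\,c+z+bq). \]
It has the automorphism $\Theta(q,p,z)=(p,-q,z-pq)$. Until Section \ref{sec-cons}, $\alpha$ denotes the contact form $dz-p\,dq$. It is left invariant and $\Theta$-invariant. Set
\[ X=\Heis(\Z)\backslash\Heis(\R),\qquad \pi:X\to T^2,\quad \pi(q,p,z)=(q,p), \]
and let $SX=X\times\R_+$ be the symplectization, with the form $d(r\alpha)$.

A function $E$ on $T^2$, possibly time-dependent, is a contact Hamiltonian on $X$. Its flow $\phi_E^t$ preserves $\alpha$ and covers a Hamiltonian flow on $T^2$, which we denote by the same symbol. On $SX$, the flow $\phi_E^t\times\id$ is generated by $rE$. For example, a function $h(q)$ has the flow $(q,\,p+th',\,z+th)$.

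Denote by $h_3,\dots,h_{12}$ the ten functions
\[ c,\quad c\cos2\pi q,\quad c\sin2\pi q,\quad c\cos2\pi p,\quad c\sin2\pi p,\qquad c\in\{1,\sqrt2\}. \]
Let $\Gamma$ be the group generated by their time-one maps, and let $\bar\Gamma$ be its $C^\infty$-closure in the diffeomorphism group of $X$.

\begin{lemma}\label{dense}
$\bar\Gamma$ contains the flow of every $E\in C^\infty(T^2)$. In particular, all orbits of $\Gamma$ are dense in $X$.
\end{lemma}

\begin{proof}
The functions whose flows lie in $\bar\Gamma$ form a closed subset $\mathfrak g$ of $C^\infty(T^2)$, which is a linear subspace by the Trotter product formula. It is $\bar\Gamma$-invariant, so differentiating $E\circ\phi_F^t$ shows that it is closed under Poisson brackets. Since $\Z+\sqrt2\,\Z$ is dense in $\R$, it contains $h_3,\dots,h_{12}$. The bracket of the Fourier modes with frequencies $k,l\in\Z^2$ is a non-zero multiple of the mode $k+l$ whenever $k,l$ are linearly independent. Starting from $(\pm1,0)$ and $(0,\pm1)$ we obtain every non-zero frequency. Hence $\mathfrak g=C^\infty(T^2)$.
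\end{proof}

Fix a Riemannian metric on $X$, and let $B(a)$ be the open ball of radius $a$ around the origin $o$. The cube $C=(-\frac12,\frac12)^3$ is embedded in $X$. Fix $\delta>0$ with $\overline{B(100\delta)}\subset C$. We call a diffeomorphism of $X$ {\it small} if it moves every point by less than $\delta$.

\begin{lemma}\label{finger}
There is an open round disc $U'\subset T^2$ centered at $\pi(o)$ with the following property. Given $b,b'\in U'$ and $\ep>0$, there is a function $E$ with $|E|<\ep$, supported in any given neighborhood of the segment $[b,b']$, such that $\phi_E^1(b)=b'$ and each $\phi_E^s$, $s\in[0,1]$, moves the points of $X$ by less than $\delta/2$.
\end{lemma}

\begin{proof}
Take orthonormal coordinates $(x,y)$ in which the segment is $[0,\ell]\times\{0\}$. Put $E=\pm\ell\,\chi(x)\,\kappa\, c(y/\kappa)$. Here $\chi$ is a cut-off function equal to $1$ near $[0,\ell]$, and $c$ is compactly supported with $c(y)=y$ near $0$ and $|c'|\leq1$. Then $|\partial_yE|\leq\ell$, while $E$ and $\partial_xE$ tend to zero with $\kappa$. The contact vector field of $E$ is bounded by a constant times $||E||_{C^1}$, so any sufficiently small $U'$ will do.
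\end{proof}

\section{Liouville foliations}\label{sec-liou}

\begin{dfn}\label{dfn-liou}
A {\it Liouville foliation} of rank $2m$ is a manifold $N$ with a $1$-form $\lambda$ such that $d\lambda$ has constant rank $2m$ and $\lambda$ vanishes on $T\cF=\ker d\lambda$. A {\it morphism} is a smooth map between Liouville foliations of the same rank which pulls back one $1$-form to the other. A homotopy is {\it leafwise} if it is smooth and each of its tracks is tangent to $\cF$.
\end{dfn}

Comparing ranks, one sees that a morphism maps leaves into leaves and is transverse to the foliation of the target. Moreover, if $\Phi:K\times[0,1]\to N$ is a leafwise homotopy, then by Cartan's formula $\Phi^*\lambda$ is the pull-back of $\Phi_0^*\lambda$ from $K$. The total space of a fiber bundle over a Liouville foliation will always carry the pulled-back form.

\subsection{Examples}
Let $\K$ be the ring $\R\times\R$, with $\R$ embedded diagonally. The two real embeddings of $\Z[\sqrt2]$ identify it with a subring $\fo\subset\K$, which is a lattice. Let $\mu=3+2\sqrt2$. It is a unit of $\fo$, acting on $\K$ as $(\mu,\mu^{-1})$. When a $\K$-valued variable appears in a differential form, we mean its first component.

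\begin{ex}\label{ex-sol}
The quotient $P$ of $\R_+\times\K/\fo$ by $(r,x)\mapsto(r/\mu,\mu x)$ is a closed $3$-manifold, and $r\,dx$ makes it a Liouville foliation of rank $2$. The bundles $TP$ and $TP/T\cF$ are trivial.
\end{ex}

\begin{ex}\label{ex-list}
Let $f=(f_1,\dots,f_k)$ be a list of smooth functions on $\R/\Z$ such that the vectors $f(q)$ and $f'(q)$ are linearly independent for all $q$. Define the closed manifold
\[ N_f=\big(\R/\Z\times\R_+\times(\K/\fo)^k\big)\big/\,(q,r,x)\sim(q,r/\mu,\mu x), \]
with $\lambda=r\sum f_i(q)\,dx_i$. We refer to $x_i$ as the coordinate of $f_i$. On the universal cover, $\lambda$ is the pull-back of $r\alpha$ by the submersion to $\R^3\times\R_+$ given by $q$, $r$ and the first components of
\begin{equation}\label{eq-dev}
p=\sum f_i'(q)\,x_i,\qquad z=\sum f_i(q)\,x_i .
\end{equation}
So $N_f$ is a Liouville foliation of rank $4$. Its leaves are the images of the fibers of this submersion, which are affine spaces.

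We also allow lists consisting of $f_1=1$, $f_2=q$, followed by periodic functions. In this case $q\in\R$, and we divide in addition by
\[ (q,r,x_1,x_2,x_3,\dots)\mapsto(q+1,r,x_1-x_2,x_2,x_3,\dots). \]
If a list $f$ of either kind is a sublist of $\hat f$, then setting the extra coordinates equal to zero gives a morphism $N_f\to N_{\hat f}$. We call it the inclusion.
\end{ex}

\begin{ex}\label{ex-heis}
Let $N_H$ be the quotient of $(\Heis(\fo)\backslash\Heis(\K))\times\R_+^2$ by the maps
\[ (q,p,z,r_1,r_2)\mapsto(uq,\,vp,\,uvz,\,r_1/u,\,r_2/v),\qquad u,v\in\mu^{\Z}. \]
It is a bundle over a $2$-torus whose fiber is a closed nilmanifold. The form $r_1r_2\,\alpha$ makes it a Liouville foliation of rank $4$. The map $\Theta$, combined with the exchange of $r_1$ and $r_2$, is a morphism of $N_H$ to itself, still denoted by $\Theta$. We also have the morphism
\begin{equation}\label{eq-toH}
N_{(1,q)}\to N_H,\qquad (q,r,x_1,x_2)\mapsto(q,\,x_2,\,x_1+qx_2,\,1,\,r).
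\end{equation}
It is well defined, because the identifications in $N_{(1,q)}$ become left multiplications by elements of $\Heis(\fo)$ and the map above with $(u,v)=(1,\mu)$.
\end{ex}

Example \ref{ex-sol} is the skeleton of a Liouville domain from \cite{Mit95}, and the fiber in Example \ref{ex-heis} is the Borel-Smale nilmanifold \cite{Sma67}. Units of number fields are used in a similar way in \cite{MNW13}.

\subsection{Gluing}
Let $N$ be a closed Liouville foliation, whose components may have different dimensions. Embed $N$ in a Euclidean space with normal bundle $\nu$. For a large integer $e$, let $N^+$ be the fiberwise one-point compactification of $\nu\oplus\R^e$. It is a sphere bundle over $N$, and all its components have the same dimension. The total space of $\nu\oplus\R^e$ is parallelizable. The manifold $N^+$ is stably parallelizable, since it bounds a tubular neighborhood of $N$ in a Euclidean space.

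Suppose a morphism $K\to N^+$ is an embedding. By transversality its normal bundle can be realized inside $T\cF$. The exponential maps of the leaves then give a tubular neighborhood whose fibers lie in leaves. On such a {\it leafwise tubular neighborhood}, the $1$-form is the pull-back of the $1$-form of $K$.

\begin{lemma}\label{glue}
Let $\varphi_0,\varphi_1:K\to N$ be morphisms of closed Liouville foliations, with $K$ connected. Then there are a closed Liouville foliation $N'$ and a morphism $\jmath:N\to N'$ such that $\jmath\varphi_0$ and $\jmath\varphi_1$ are leafwise homotopic, and every leaf of $N'$ meets $\jmath(N)$.
\end{lemma}

\begin{proof}
Choose embeddings $\iota_0,\iota_1:K\to\R^{e-1}$ with disjoint images. The maps $(\varphi_i,0,\iota_i)$ are morphisms, and they embed $K$ as disjoint submanifolds $K_0,K_1$ of the parallelizable manifold $\nu\oplus\R^{e-1}$. Both normal bundles are stable inverses of $TK$, so for large $e$ they are isomorphic to one bundle $\nu_K$. Take leafwise tubular neighborhoods in $\nu\oplus\R^{e-1}$, and multiply them by the last coordinate $t$ of $\R^e$. This gives disjoint leafwise tubular neighborhoods of $K_0$ and $K_1$ in $N^+$, which we identify with the open unit disc bundle of $\nu_K\oplus\R$.

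Remove $K_0$ and $K_1$, and glue the two punctured neighborhoods by $v\mapsto(1-|v|)v/|v|$. The result is a closed manifold $N'$. The $1$-forms match, since both are pulled back from $K$. Let $\jmath$ be the section at infinity.

The rays $\{t>0\}$ issuing from corresponding points of $K_0$ and $K_1$ are glued into one path. These paths form a leafwise homotopy from $\jmath\varphi_0$ to $\jmath\varphi_1$. Finally, every point outside $K_0\cup K_1$ can be joined to infinity in its sphere fiber by increasing $|t|$, and such a path misses $K_0\cup K_1$.
\end{proof}

Note that $\varphi_0$ and $\varphi_1$ need not be injective. This will allow us to fill leafwise loops by discs.

\section{Flexible foliations}\label{sec-flex}

\subsection{The local model}\label{ss-model}
Choose disjoint closed intervals $V_1,V_2\subset\R/\Z$ with $V_i\times\{0\}\subset U'$, and a closed interval $I_i$ in the interior of each $V_i$. Let $u_i$ be a smooth function on $\R/\Z$ which has simple zeros at the two endpoints of $I_i$ and no other zeros. For $i=1,2$, set
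\[ \varrho_i=e^{-1/u_i^2},\qquad h_i=c_0\,\varrho_i \text{ on } I_i,\qquad h_i=0 \text{ elsewhere}, \]
and $g_i=\phi_{h_i}^1$. We take $c_0>0$ so small that $|h_i'|<1$, the map $g_i$ is small, and $g_i(I_i\times\{0\})\subset U'$. We now have twelve functions $h_1,\dots,h_{12}$.

In the plane with coordinates $w=(w_1,w_2)$, consider the squares $\Pi_i=[2i,2i+1]\times[0,1]$. Let
\[ \Omega_i=\{(q,p,z)\in C\,|\,q\notin I_i\}\times\R_+\subset SX \quad\text{for } i=1,2, \]
and $\Omega_i=\emptyset$ for $i\geq3$. Define the open set
\[ O=(\R^2\times SX)\setminus\bigcup_{i=1}^{12}\Pi_i\times(SX\setminus\Omega_i). \]
Fix a smooth function $\tau:\R\to[0,1]$, equal to $0$ on $(-\infty,\frac13]$ and to $1$ on $[\frac23,\infty)$. Define a $1$-form $\cA$ on $O$ by
\[ \cA=\sum_{i=1}^{12} r\,h_i\,\tau'(w_1-2i)\,dw_1 \ \text{ if } w_2>\tfrac12,\qquad \cA=0 \ \text{ if } w_2\leq\tfrac12 . \]
It is smooth because $h_i=0$ on $\Omega_i$. Put $\lambda_O=r\alpha+\cA$. The map $(t,x)\mapsto\phi_h^t(x)$ pulls $\alpha$ back to $\alpha+h\,dt$. So $\lambda_O$ is locally the pull-back of $r\alpha$ by a submersion, and $(O,\lambda_O)$ is a connected Liouville foliation of rank $4$.

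The holonomy around $\Pi_i$ is the time-one map of $\pm h_i$. For $i=1,2$, the loop around $\Pi_i$ bounds a leafwise disc over $\Omega_i$. These are the two vanishing cycles.

\begin{dfn}\label{dfn-flex}
A presymplectic manifold $(N,\omega)$ is called {\it flexible} if for some $j\geq2$ there is an open embedding $O\times\R^j\to N$ which pulls $\omega$ back to $d\lambda_O$ and whose image meets every leaf. A Liouville foliation $(N,\lambda)$ is flexible if $(N,d\lambda)$ is.
\end{dfn}

\subsection{Proof of Proposition \ref{exist}}
The main point is the following lemma.

\begin{lemma}\label{realize}
There is a morphism from $O$ to a closed Liouville foliation whose image meets every leaf.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{exist}]
Let $\varphi:O\to N$ be given by Lemma \ref{realize}. Then $N$ is connected. Its $1$-form has no zeros, since the zero set is a union of leaves and $\lambda_O$ has no zeros.

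The pull-back of $TN/T\cF$ to $O$ is isomorphic to the pull-back of $T(SX)$, which is a trivial symplectic bundle. So $\varphi$ lifts to the unitary frame bundle of $TN/T\cF$. Replacing $N$ by this frame bundle, we may assume that $TN/T\cF$ is trivial. Next, choose a proper embedding $\iota:O\to\R^e$ with $e$ large. The morphism $(\varphi,0,\iota):O\to\nu\oplus\R^e\subset N^+$ is an embedding. Its normal bundle is trivial, because $O$ and $\nu\oplus\R^e$ are parallelizable and $e$ is large. A leafwise tubular neighborhood is an open embedding $O\times\R^j\to N^+$ preserving the $1$-forms. It meets every leaf, since both bundles that we used have connected fibers. Thus $N^+$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Lemma \ref{realize}]
The loops around the squares will be circles in the torus fibers of some $N_f$. The difficulty is to fill the first two of them over a proper open subset, because Lemma \ref{glue} only allows gluing along closed manifolds. We will first create extra holonomy which makes this open subset cocompact.

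\medskip
\noindent{\it Step 1. A symmetry of $h_i$.} Let $i\in\{1,2\}$, and let $J_i$ be the complement of $I_i$ in $\R/\Z$. Let $\psi_i$ be the time-one map of the vector field $u_i^3\partial_q$. The derivative of $\log\varrho_i$ along this field is $2u_i'$, which is smooth on the whole circle. Hence $a_i=\varrho_i/(\varrho_i\circ\psi_i)$ extends to a smooth positive function on $\R/\Z$.

Choose $s_i:J_i\to\R$ with $u_i^3s_i'=1$. It is a diffeomorphism and $s_i\circ\psi_i=s_i+1$. Define a pair of functions by
\[ e_i=\varrho_i\cdot(\cos2\pi s_i,\ \sin2\pi s_i)\ \text{ on } J_i,\qquad e_i=0 \ \text{ on } I_i . \]
They are smooth, because each derivative of $s_i$ is bounded by a constant times a power of $1/|u_i|$. On $J_i$ the vectors $e_i$ and $e_i'$ are linearly independent. With $c=(\cos2\pi q,\sin2\pi q)$, consider the lists
\[ f^i=(c,\,e_i,\,h_i),\qquad \tilde f^i=a_i\cdot(f^i\circ\psi_i)=(a_i\cdot(c\circ\psi_i),\,e_i,\,h_i). \]
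The formula
\[ D_i(q,r,x)=\big(\psi_i^{-1}(q),\ r/a_i(\psi_i^{-1}(q)),\ x\big) \]
defines a morphism $D_i:N_{f^i}\to N_{\tilde f^i}$.

\medskip
\noindent{\it Step 2. First gluing.} Let $f$ be the list $(1,q)$ followed by the entries of $f^1,\tilde f^1,f^2,\tilde f^2$ and by those of $h_3,\dots,h_{12}$ which depend only on $q$. The common entries $e_i,h_i$ of $f^i$ and $\tilde f^i$ are listed only once. Starting from $N_f\sqcup N_H$, apply Lemma \ref{glue} successively to the following pairs of morphisms:
\begin{itemize}
\item[(a)] the inclusion $N_{(1,q)}\to N_f$ and the morphism \eqref{eq-toH};
\item[(b)] the identity of $N_H$ and $\Theta$;
\item[(c)] for $i=1,2$, the inclusion $N_{f^i}\to N_f$ and the composition of $D_i$ with the inclusion $N_{\tilde f^i}\to N_f$.
\end{itemize}
We obtain a closed Liouville foliation $N'$ in which each pair has become leafwise homotopic. From now on we omit the morphisms $\jmath$ from the notation.

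\medskip
\noindent{\it Step 3. Second gluing.} Let $\tilde K_i\subset N_{f^i}$ be the submanifold on which $q\in J_i$ and the coordinates of $c$ vanish. It is a Liouville foliation of rank $4$, since $e_i$ and $e_i'$ are independent. The formula for $D_i$ defines an automorphism of $\tilde K_i$. The function $s_i(q)$ is proper on $\tilde K_i$, and $D_i$ decreases it by $1$. So $K_i=\tilde K_i/D_i$ is a {\it closed} Liouville foliation.

By (c), there is a leafwise homotopy $\varphi_t:\tilde K_i\to N'$, stationary near $t=0,1$, from the inclusion $\varphi_0$ to $\varphi_0\circ D_i$. Extend it to all $t\in\R$ by $\varphi_{t+1}=\varphi_t\circ D_i$. Then
\[ (q,r,x)\mapsto\varphi_{s_i(q)}(q,r,x) \]
is $D_i$-invariant and leafwise homotopic to $\varphi_0$. Hence it descends to a morphism $K_i\to N'$.

On the other hand $h_i=0$ on $J_i$. So forgetting the coordinate of $h_i$ is a morphism from $K_i$ onto another closed Liouville foliation $K_i'$. Starting from $N'\sqcup K_1'\sqcup K_2'$, apply Lemma \ref{glue} to these two morphisms out of $K_i$, for $i=1,2$. Call the result $N$. By construction,
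\begin{equation}\label{eq-kill}
\begin{gathered}
\text{the inclusion } \tilde K_i\to N \text{ is leafwise homotopic to a map}\\
\text{which does not depend on the coordinate of } h_i .
\end{gathered}
\end{equation}

\medskip
\noindent{\it Step 4. Loops and discs.} Define a morphism
\[ \iota:SX\to N_{(1,q)}\subset N_f,\qquad \iota(q,p,z,r)=(q,\,r,\,z-pq,\,p). \]
By \eqref{eq-dev}, its image meets every leaf of $N_f$. Its composition with \eqref{eq-toH} is $(x,r)\mapsto(x,1,r)$, whose image meets every leaf of $N_H$. Since $K_i\to K_i'$ is surjective, it follows from Lemma \ref{glue} that $\iota(SX)$ meets every leaf of $N$.

The morphisms $(x,r)\mapsto(\Theta x,r^t,r^{1-t})$ form a leafwise homotopy in $N_H$. Together with (a) and (b), this shows that $\iota$ and $\iota\circ\Theta$ are leafwise homotopic in $N$.

We claim that for $i=1,\dots,12$ there is a smooth map $\Lambda^i:[0,1]\times SX\to N$, equal to $\iota$ for $t$ near $0$ and $1$, such that
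\[ (\Lambda^i)^*\lambda=r(\alpha+h_i\,\tau'(t)\,dt). \]
If $h_i$ depends only on $q$, take $\iota$ and set the coordinate of $h_i$ equal to $\tau(t)$. This closes up because $1\in\fo$. Otherwise $h_i=h_k\circ\Theta$, where $h_k$ depends only on $q$. In this case use $\Lambda^k_t\circ\Theta$ for $t\in[\frac13,\frac23]$, and a leafwise homotopy between $\iota$ and $\iota\circ\Theta$ on the two remaining intervals. This proves the claim.

For $i=1,2$, the restriction of $\Lambda^i$ to $\Omega_i$ is a family of leafwise loops. We now contract it along the leaves. For $(q,p,z,r)\in\Omega_i$, in the coordinates of the cube $C$, there is a unique $y\in\R^2$ with $y\cdot e_i(q)=z$ and $y\cdot e_i'(q)=p$. Deform linearly the coordinates of $(1,q)$ from $(z-pq,p)$ to $0$, and simultaneously those of $e_i$ from $0$ to $y$. By \eqref{eq-dev}, this is a leafwise homotopy. It ends with a family of loops in $\tilde K_i$ along which only the coordinate of $h_i$ varies, and by \eqref{eq-kill} this family is leafwise homotopic to a family of constant loops. Turning the free contraction into a based one in the usual way, we get a smooth family
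\[ \Lambda^i_{t,u}:\Omega_i\to N,\qquad (t,u)\in[0,1]^2, \]
which is leafwise in $(t,u)$, equals $\Lambda^i_t$ near $u=1$, and equals $\iota$ near the other three sides of the square.

Finally, define $\varphi:O\to N$ by
\[ \varphi(w,\cdot)=\begin{cases}\Lambda^i_{w_1-2i} & \text{if } w_1\in[2i,2i+1],\ w_2>1,\\ \Lambda^i_{w_1-2i,\,w_2} & \text{if } w\in\Pi_i,\ i=1,2,\\ \iota & \text{otherwise.}\end{cases} \]
It is smooth, it satisfies $\varphi^*\lambda=\lambda_O$, and its image contains $\iota(SX)$.
\end{proof}

\section{Proof of Proposition \ref{soft}}\label{sec-soft}

\subsection{Soft points}
Let $N\subset W$ be a closed coisotropic submanifold. A Hamiltonian vanishing on $N$ moves the points of $N$ along their leaves, and such flows act transitively on each leaf. By \eqref{eq-comp}, these Hamiltonians define a subgroup $\cS\subset\widetilde{\Ham}_c(W)$. Its Hofer closure $\bar\cS$ is again a subgroup. Call $x\in W$ {\it soft} if it has a neighborhood $U$ such that every Hamiltonian compactly supported in $U$ generates an element of $\bar\cS$. The next lemma adapts Usher's arguments on the rigid locus in \cite{Ush14,Ush19} to the universal cover.

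\begin{lemma}\label{soft-basic} The following statements hold.
\begin{itemize}
\item[(1)] The soft points form an open set. It contains $W\setminus N$ and meets $N$ in a union of leaves.
\item[(2)] Let $U$ be open. If there are elements $\phi$ of arbitrarily small norm with $\phi(U)\cap N=\emptyset$, then the points of $U$ are soft.
\item[(3)] If all points are soft, then $\bar\cS=\widetilde{\Ham}_c(W)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (1), note that softness is invariant under $\cS$. For (2), let $\psi$ be supported in $U$. Then $\phi\psi\phi^{-1}$ is supported away from $N$, so it lies in $\cS$, and its distance from $\psi$ is at most $2||\phi||$.

For (3), let $F$ and $G$ be autonomous. By \eqref{eq-comp}, the distance from $\phi_F^t\phi_G^t$ to $\phi_{F+G}^t$ is $O(t^2)$. By bi-invariance, $(\phi_F^{t/k}\phi_G^{t/k})^k$ converges to $\phi_{F+G}^t$. A partition of unity now shows that all autonomous flows lie in $\bar\cS$. These generate a dense subgroup, since every Hamiltonian is a uniform limit of piecewise autonomous ones.
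\end{proof}

\subsection{Local model analysis}
From now on $N$ is flexible, and we fix $r_0>0$. View $\cA$ as a covector on $\R^2$ depending on a point of $O$. The equation $\eta=\cA$ embeds $O$ as a coisotropic submanifold of
\[ \{(w,\eta,y)\in T^*\R^2\times SX \,|\, (w,y)\in O\},\qquad \omega=d(\eta\cdot dw+r\alpha). \]
We regard this space as an open subset of $(T^*\R^2\times\R_+)\times X$. By Gotay's theorem, every compact subset of $O$ has a neighborhood $M'$ for which there is an open symplectic embedding
\[ M'\times D^j\to W \]
such that the preimage of $N$ is $N'\times L^j$. Here $N'=O\cap M'$, $D$ is a small disc around the origin in the plane with coordinates $(u,v)$, and $L=D\cap\{v=0\}$. We take the compact subset to contain the trajectories specified in the next proof.

\begin{lemma}\label{push}
There are a point $w_0\in\R^2$, independent of $r_0$, and a neighborhood $Q$ of $(w_0,0,r_0)$ in $T^*\R^2\times\R_+$ with $Q\times X\subset M'$, such that the following holds.
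\begin{itemize}
\item[(1)] For every $\gamma\in\Gamma$ there is $T_\gamma\in\Ham_c(M')$, generated by a Hamiltonian vanishing on $N'$, which equals $\id\times\gamma$ on $Q\times X$.
\item[(2)] For $i=1,2$ there is a compactly supported Hamiltonian $K^i_t$ on $M'$, vanishing on $N'$ and on $\{q\notin V_i\}$, whose time-one map equals $\id\times g_i$ on $Q\times B(100\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $w_0$ far below the squares. Then for each $i$, the convex hull of $w_0$ and a small neighborhood of $\Pi_i$ misses the half-strips $[2k,2k+1]\times[0,\infty)$ with $k\neq i$. In this convex hull choose a loop $c(t)$, based at $w_0$ and stationary near $t=0,1$, which avoids $\Pi_i$ and goes once counterclockwise around it.

Consider the Hamiltonian $(\eta-\cA)\cdot\dot c(t)$ for $w$ near $c(t)$. Locally $\cA=rh_i\,d\vartheta$ for a function $\vartheta(w)$. Hamilton's equations show that $\dot w=\dot c$, that $rh_i$ and $\eta-\cA$ are constant, and that the $SX$-component moves along $-d\vartheta(\dot c)X_{rh_i}$. The integral of $d\vartheta$ over $c$ is $-1$, and $\cA=0$ near $w_0$. So the time-one map is $\id\times\phi^1_{h_i}$ near $\{(w_0,0,r_0)\}\times X$. The trajectories of this last set form a compact subset of $O$, and we cut off the Hamiltonian away from them. This proves (1) for the ten generators of $\Gamma$, with a common $Q$. Since $Q\times X$ is invariant, (1) follows for all $\gamma$.

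For (2), let $\chi(q)$ be a cut-off function supported in $V_i$ and equal to $1$ near $I_i$. Consider
\[ K^i_t=\chi(q)\,(\eta-\cA)\cdot\dot c(t) \]
for $w$ near $w_0+\chi(q)(c(t)-w_0)$ and $(q,p,z)\in C$. These points lie in the model, since $\Pi_i$ has not been removed over $\Omega_i$. The flow preserves $q$ and $r$. For $q$ near $I_i$ it is the flow computed above. For $q\notin I_i$ we have $K^i_t=\chi(q)\,\eta\cdot\dot c$. Then $\eta$ and $z$ are constant, and the velocities of $w$ and $p$ are constant linear functions of $\dot c$. So $w$ and $p$ return to their initial values, and the time-one map is the identity, as is $g_i$. It remains to cut off away from the trajectories of $\{(w_0,0,r_0)\}\times\overline{B(100\delta)}$ and to shrink $Q$.
\end{proof}

\subsection{Shortcuts}
Put $M=M'\times D$ and $N_M=N'\times L$. Choose disjoint closed discs $D_1,D_2\subset D$ of the same radius centered on $L$, and smaller concentric open discs $D_1',D_2'$, again of the same radius. Choose open balls $Q''\Subset Q'\Subset Q$ around $(w_0,0,r_0)$. Set
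\[ Q_0=Q''\times D_1',\qquad \cU(a)=Q_0\times B(a)\subset M . \]

\begin{dfn}\label{dfn-short}
An {\it $\ep$-shortcut} on $\cU(a)$ is a smooth family $\sigma_{t,s}\in\Ham_c(M)$, $t,s\in[0,1]$, with the following properties.
\begin{itemize}
\item[(i)] $\sigma_{t,s}=\id$ if $s=0$ or $t$ is near $0$, and $\sigma_{t,s}$ does not depend on $t$ for $t$ near $1$.
\item[(ii)] The path $t\mapsto\sigma_{t,1}$ is generated by a Hamiltonian vanishing on $N_M$.
\item[(iii)] The Hamiltonian $G_{t,s}$ of the path $s\mapsto\sigma_{t,s}$ satisfies $|G_{t,s}|\leq\ep$.
\item[(iv)] On $\cU(a)$ we have $\sigma_{1,s}=\id\times k_s$ and $G_{1,s}=rE_s$, where $E_s$ is a Hamiltonian on $T^2$ and $k_s$ is its flow on $X$.
\end{itemize}
We call $k_s$ the {\it trace} of the shortcut.
\end{dfn}

The next lemma is a parametric form of the commutator estimate of Eliashberg-Polterovich \cite{EP93}. This is where the vanishing cycles are used.

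\begin{lemma}\label{short}
For every $\ep>0$ there is an $\ep$-shortcut on $\cU(50\delta)$ such that each $k_s$ is a product of eight small maps, and $k_1$ sends some point of $U'$ to a different point of $U'$.
\end{lemma}

\begin{proof}
We first choose the trace. Pick $b_i\in I_i\times\{0\}$ with $g_i(b_i)\neq b_i$. Since $g_i$ preserves $q$, the points $g_1^{-1}(b_1)$ and $g_2(b_2)$ are not on the segment $[b_2,b_1]$. By Lemma \ref{finger}, there is a flow $d_s$ of small maps which fixes these two points and satisfies $d_1(b_2)=b_1$. Its Hamiltonian $E$ may be taken as $C^0$-small as we wish. With $[a,b]=aba^{-1}b^{-1}$, a direct computation on $T^2$ gives
\[ [g_1,\,d_1g_2d_1^{-1}]\,(g_2(b_2))=b_1 , \]
and $g_2(b_2)$, $b_1$ are distinct points of $U'$. Using Lemma \ref{dense}, choose $\gamma\in\Gamma$ close to $d_1$, and put
\[ \gamma_s=d_{s-1}\gamma,\qquad k_s=[g_1,\,\gamma_sg_2\gamma_s^{-1}]. \]
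If $\gamma$ is close enough to $d_1$, then each $\gamma_s$ is small, $k_1$ has the required property, and
\begin{equation}\label{eq-disj}
\gamma_0(\{q\in V_2\})\cap\{q\in V_1\}=\emptyset .
\end{equation}

Now we pass to $M$. Let $\hat E$ be $rE$ times a cut-off function on $Q$ equal to $1$ on $Q'$, and put $T_s=\phi_{\hat E}^{s-1}\,T_\gamma$. Then $T_s=\id\times\gamma_s$ on $Q'\times X$. We let $T_s$ act on $M$, trivially on the factor $D$.

Let $\chi_i$ be a cut-off function supported in $D_i$ and equal to $1$ on $D_i'$. Let $\Phi^i_t$ be the flow of $\chi_iK^i_t$ on $M$. It is supported in $\{q\in V_i\}\times D_i$. Finally, let $\beta$ be the time-one map of $v\chi$, where $\chi$ is a compactly supported function on $Q'\times D$ which equals a suitable constant on a large subset, so that $\beta$ maps $Q''\times D_2'\times X$ onto $Q''\times D_1'\times X$ by a translation in $u$. The map $\beta$ preserves $N_M$, is supported in $\cZ=Q'\times D\times X$, and preserves the projection to $T^2$. Define
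\[ \Psi_{t,s}=\beta\,T_s\,\Phi^2_t\,T_s^{-1}\beta^{-1},\qquad \sigma_{t,s}=[\Phi^1_t,\Psi_{t,s}]. \]

Inside $\cZ$, the support of $\Psi_{t,0}$ lies over $\gamma_0(\{q\in V_2\})$. Outside $\cZ$, it lies in $M'\times D_2$. By \eqref{eq-disj}, it is disjoint from the support of $\Phi^1_t$. So $\sigma_{t,0}=\id$. The rest of (i) holds because $K^i_t=0$ near $t=0,1$. Property (ii) holds because $\beta$ and $T_1=T_\gamma$ preserve $N_M$, and $\chi_iK^i_t$ vanishes on $N_M$.

By \eqref{eq-comp}, the Hamiltonians of $\Psi$ and $\sigma$ in the variable $s$ are
\[ G'=\hat E\circ\beta^{-1}-\hat E\circ\beta^{-1}\Psi^{-1},\qquad G=G'\circ(\Phi^1)^{-1}-G'\circ\sigma^{-1}. \]
Thus $|G|\leq4\max|\hat E|$, which gives (iii). For (iv), evaluate these formulas at $t=1$ and at a point of $\cU(50\delta)$. Its $X$-component is moved by at most eleven small maps, so it never leaves $B(99\delta)$. Hence $\Phi^1_1$ acts throughout as $\id\times g_1$, and $\Psi_{1,s}$ as $\id\times\gamma_sg_2\gamma_s^{-1}$. The formulas therefore reduce to those for $k_s$ and its Hamiltonian.
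\end{proof}

Fix a closed disc $\bar U\subset U'$ centered at $\pi(o)$, and let $k_1$ be as in Lemma~\ref{short}.

\begin{lemma}\label{span}
Consider the functions $K-K\circ\rho k_1^{-1}\rho^{-1}$, where $K\in C^\infty(T^2)$ and $\rho\in\bar\Gamma$ is small. The restrictions to $\bar U$ of their finite sums are dense in $C^0(\bar U)$.
\end{lemma}

\begin{proof}
If not, then by the Hahn-Banach theorem a non-zero signed measure supported in $\bar U$ annihilates all of them. This measure, and hence its support, is invariant under every $\rho k_1\rho^{-1}$. Take $b$ in the support, and distinct points $b',b''\in U'$ with $k_1(b')=b''$. By Lemma \ref{finger}, we can first move $b''$ to a generic point of $U'\setminus\bar U$ while fixing $b'$, and then move $b'$ to $b$ while fixing that point. The composition $\rho$ is small and lies in $\bar\Gamma$, and $\rho k_1\rho^{-1}(b)\notin\bar U$. This is a contradiction.
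\end{proof}

\subsection{Disjunction with small energy}
We now use a second factor $D$ to place many shortcuts side by side. Their effects add up, whereas the energy is only the maximum of their energies.

\begin{proof}[Proof of Proposition \ref{soft}]
Let $a$ be the area of $D$. Using polar coordinates, identify $D\setminus\{0\}$ symplectically with $A=(0,1)\times\R/a\Z$, with coordinates $(t,\theta)$, so that $L$ corresponds to $\theta\in\{0,a/2\}$. Choose a closed ball $Q_1\subset Q_0$, centered at $(w_0,0,r_0)$ times the center of $D_1$, on which $|r/r_0-1|\leq\frac1{10}$. Consider the compact set
\[ \cT=Q_1\times\big(\overline{B(\delta)}\cap\pi^{-1}(\bar U)\big)\times[\tfrac13,\tfrac23]\times[-\tfrac a{20},\tfrac a{20}]\subset M\times A . \]
Given $\ep>0$, we will move $\cT$ off $N_M\times L$ by an isotopy of norm at most $4\ep$. Note that $\cT$ does not depend on $\ep$.

\medskip
\noindent{\it Step 1. The target.} Let $\sigma$ be the $\ep$-shortcut of Lemma \ref{short}, with trace $k_s$. By Lemma \ref{span}, there is a sum
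\[ F=\sum_{i=1}^{l}F_i,\qquad F_i=K_i-K_i\circ\rho_ik_1^{-1}\rho_i^{-1}, \]
with $|r_0F-a/4|<a/8$ on $\bar U$. Consequently
\begin{equation}\label{eq-off}
0<\theta+rF<a/2\quad\text{on } \cT .
\end{equation}

\medskip
\noindent{\it Step 2. Shortcuts with tiny traces.} Let $\ell$ be a large integer. The constants in $O(\cdot)$ below may depend on all previous choices, but not on $\ell$. For small $\rho',\rho''\in\Gamma$, formula \eqref{eq-comp} shows that
\[ (T_{\rho'}\sigma T_{\rho'}^{-1})\,(T_{\rho''}\sigma T_{\rho''}^{-1})^{-1} \]
is a $2\ep$-shortcut on $\cU(20\delta)$. Its trace is
\begin{equation}\label{eq-trace}
(\rho'k_s\rho'^{-1})\,(\rho''k_s\rho''^{-1})^{-1}.
\end{equation}

Consider the path \eqref{eq-trace} for $\rho'=\phi_{K_i}^{\kappa}\rho_i$ and $\rho''=\rho_i$. At $\kappa=0$ it is the identity, and its Hamiltonian in the variable $\kappa$ is $K_i-K_i\circ\rho_ik_s^{-1}\rho_i^{-1}$. By \eqref{eq-two}, its Hamiltonian in the variable $s$ is
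\[ \kappa\,\partial_s\big(K_i-K_i\circ\rho_ik_s^{-1}\rho_i^{-1}\big)+O(\kappa^2) \]
in the $C^2$-norm. Now take $\kappa=1/\ell$, and approximate $\rho'$ and $\rho''$ sufficiently well by elements of $\Gamma$. These elements are small when $\ell$ is large. We obtain $2\ep$-shortcuts $\sigma^i$ on $\cU(20\delta)$, with traces $k^i_s$ generated by $E^i_s$, such that
\begin{equation}\label{eq-avg}
E^i_s=O(1/\ell),\qquad \int_0^1E^i_s\,ds=F_i/\ell+O(1/\ell^2)
\end{equation}
in the $C^2$-norm.

Divide $[0,1]$ into $\ell$ equal periods, and each period into $l$ equal subintervals. On the $i$-th subinterval of each period, let $\bar t\in[0,1]$ be the rescaled variable $t$, and put
\[ \hat\sigma_{t,s}=\sigma^i_{\bar t,s},\qquad \hat k_{t,s}=k^i_{s\tau(\bar t)} . \]
These families are defined separately on each subinterval. Let $\psi_t$, $t\in[0,1]$, be the smooth path obtained by concatenating the traces. That is, $\psi_0=\id$, and $\psi_t=\hat k_{t,1}\psi_{t_0}$ on the subinterval starting at $t_0$.

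\medskip
\noindent{\it Step 3. The first isotopy.} By \eqref{eq-avg}, the Hamiltonian $H_t$ of $\psi_t$ is $C^2$-bounded independently of $\ell$, and its average over each period is $F+O(1/\ell)$. By the averaging principle for ordinary differential equations, $\psi_t\phi_F^{-t}$ tends to the identity uniformly as $\ell\to\infty$.

Let $t\mapsto\psi_{t,s}$ be the flow of $sH_t+(1-s)F$. By \eqref{eq-two}, its Hamiltonian $G''$ in the variable $s$ satisfies
\[ G''_{t,s}\circ\psi_{t,s}=\int_0^t(H_{t'}-F)\circ\psi_{t',s}\,dt' . \]
A trajectory moves by $O(1/\ell)$ during one period. So each full period contributes $O(1/\ell^2)$ to this integral, and $G''=O(1/\ell)$. By \eqref{eq-susp},
\[ s\mapsto S[\psi_{\cdot,s}]\,S[\phi_F]^{-1} \]
is an isotopy of $Q_0\times X\times A$ which starts at the identity and is generated by $rG''$. For large $\ell$, this Hamiltonian is bounded by $\ep$, and the isotopy takes $\cT$ into $\cU(2\delta)\times A$.

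\medskip
\noindent{\it Step 4. The second isotopy.} Over each subinterval, consider the embeddings
\[ \Xi_s=S[\hat\sigma_{\cdot,s}]\,S[\hat k_{\cdot,s}]^{-1}:\ \cU(10\delta)\times A\to M\times A . \]
They preserve $t$, and $\Xi_0$ is the inclusion. By \eqref{eq-susp} and \eqref{eq-comp}, the path $\Xi_s$ is generated by
\[ G^i_{\bar t,s}-\big(r\,\tau(\bar t)\,E^i_{s\tau(\bar t)}\big)\circ\Xi_s^{-1}, \]
where $G^i$ is the Hamiltonian of $\sigma^i$ in the variable $s$. For large $\ell$, this is bounded by $3\ep$. Near each end of the subinterval, $\Xi_s$ is the inclusion and this Hamiltonian is zero. This follows from Definition \ref{dfn-short} (i) at the left end, and from (iv) at the right end. Hence the pieces fit together into one smooth isotopy of embeddings, whose Hamiltonian is bounded by $3\ep$.

\medskip
\noindent{\it Step 5. Conclusion.} Apply the two isotopies in turn, and cut off their Hamiltonians away from the trajectory of $\cT$. We get an element of $\widetilde{\Ham}_c(M\times A)$ of norm at most $4\ep$. Over the subinterval starting at $t_0$, the path $\hat k_{t,1}^{-1}\psi_t=\psi_{t_0}$ is constant. So this element maps a point $(x,t,\theta)\in\cT$ to
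\[ S[\hat\sigma_{\cdot,1}]\big(\psi_{t_0}\phi_F^{-t}(x),\ t,\ \theta+rF(x)\big). \]
By \eqref{eq-off}, the point in parentheses is not in $N_M\times L$. By Definition \ref{dfn-short} (ii), the bijection $S[\hat\sigma_{\cdot,1}]$ maps each set $N_M\times\{(t,\theta)\}$ onto itself. Hence the image of $\cT$ is disjoint from $N_M\times L$.

Multiply the Hamiltonians by a fixed cut-off function on the remaining factors $D^{j-2}$, and extend them by zero to $W$. Since $\ep$ is arbitrary, Lemma \ref{soft-basic} shows that the leaf through the point $(w_0,o,r_0)\in O$ is soft. The set of $x\in X$ for which $(w_0,x,r_0)$ is soft is therefore open and non-empty. It is $\Gamma$-invariant by Lemma \ref{push} (1), so it is all of $X$ by Lemma \ref{dense}. This holds for every $r_0$.

Every leaf of $O$ meets $\{w_0\}\times SX$. Indeed, inside a square the leaves are parallel to the plane, and every planar path outside the squares lifts to the leaves. Since every leaf of $N$ meets $O\times\R^j$, all points are soft, and Lemma \ref{soft-basic} (3) finishes the proof.
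\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec-main}

Let $(N_0,\lambda)$ be given by Proposition \ref{exist}. Let $W_0$ be a Gotay neighborhood which retracts onto $N_0$, with a primitive extending $\lambda$. Put
\[ N_1=N_0\times S^1\subset W_0\times T^*S^1, \]
with the canonical primitive on the second factor. The restriction of the total primitive to $N_1$ is the pull-back of $\lambda$. So $N_1$ is again a flexible Liouville foliation.

\begin{lemma}\label{displace}
There is a relatively compact open neighborhood $W_1$ of $N_1$ in $W_0\times T^*S^1$ such that $N_1$ is displaced by elements of $\widetilde{\Ham}_c(W_1)$ of arbitrarily small norm.
\end{lemma}

\begin{proof}
Let $F$ be a compactly supported function on $W_0$ equal to $1$ on $N_0$. By Proposition \ref{soft}, $\phi_F^1=\sigma_1\psi_1$ in $\widetilde{\Ham}_c(W_0)$, where the Hamiltonian of $\sigma_t$ vanishes on $N_0$ and that of $\psi_t$ is bounded by $\frac12$. Thus $\sigma_t^{-1}\phi_F^t\psi_t^{-1}$ is a contractible loop. By \eqref{eq-comp}, its Hamiltonian is at least $\frac12$ on $N_0$.

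We now follow Polterovich's argument (see Theorem 2.1 in \cite{EnP09}). Reparametrize the loop by a non-decreasing function $\chi:[0,1]\to[0,1]$ equal to $0$ near $0$ and to $1$ near $1$. We get a smooth contractible loop $\vartheta_t$ whose Hamiltonian is at least $\chi'(t)/2$ on $N_0$. By \eqref{eq-susp}, $S[\vartheta]$ is Hamiltonian isotopic to the identity of $W_0\times T^*S^1$. Every point of $S[\vartheta](N_1)$ which projects to $N_0$ has $\theta\leq-\chi'(t)/2$. The shift $\theta\mapsto\theta+(\chi'(t)-1)/2$ is Hamiltonian, since $\chi'-1$ has mean zero. After this shift, such points have $\theta\leq-\frac12$. So $N_1$ is displaced by a Hamiltonian isotopy, which we cut off to have compact support.

Let $W_1$ contain $N_1$ and this support. By Proposition \ref{soft} for $N_1\subset W_1$, the displacing isotopy is a product $\phi\sigma$, where $\sigma$ preserves $N_1$ and $||\phi||$ is arbitrarily small. Then $\phi$ displaces $N_1$.
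\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P$ be as in Example \ref{ex-sol}, and let $W_P$ be a relatively compact neighborhood of $P$ in its Gotay model, with a primitive extending $r\,dx$. Put
\[ N_2=N_1\times P^{m-2}\subset W_2=W_1\times W_P^{m-2}. \]
Let $\lambda_2$ be the total primitive on $W_2$, and let $2d=\dim W_2$. Then $N_2$ is coisotropic of dimension $d+m$. The form $\lambda_2|_{N_2}$ has no zeros and defines a Liouville foliation of rank $2m$. The manifold $W_2$ is relatively compact in an exact symplectic manifold $\hat W$ whose tangent bundle is stably trivial as a complex bundle, by \eqref{eq-TW}.

For every large $n$, embed $\hat W$ smoothly in $\R^n$. Extending $\lambda_2$ by zero on the normal directions lifts this to an embedding $\hat W\to T^*\R^n=\R^{2n}$ which pulls back the canonical $1$-form to $\lambda_2$. Its symplectic normal bundle is stably trivial, and hence trivial for large $n$. By the symplectic neighborhood theorem, there is an open symplectic embedding
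\[ W_2\times B\to\R^{2n}, \]
where $B$ is a small ball in $\R^{2k}$ and $k=n-d$. The pull-back of $\lambda_0$ differs from $\lambda_2+\lambda_0$ by a closed form which is exact on $W_2\times\{0\}$, and hence exact. So it suffices to construct an exact coisotropic submanifold in $W_2\times B$.

We use a version of the figure-eight trick from \cite{Gro85}. Take Whitney's Lagrangian immersion $S^k\to B$. It has a single double point, with preimages $y_0$ and $y_1$. Choose a smooth function $t:S^k\to[0,1]$ equal to $i$ on a neighborhood $U_i$ of $y_i$, for $i=0,1$. The immersion extends to a symplectic immersion of a disc bundle $D^*S^k$. If the discs are small enough, then of any two distinct points with the same image, one lies over $U_0$ and the other over $U_1$. Since $k\geq2$, the pull-back of $\lambda_0$ differs from the canonical form $\lambda_{\rm can}$ by an exact form.

By Lemma \ref{displace}, there is a Hamiltonian $G_t$ on $W_2$, pulled back from $W_1$ and as $C^0$-small as we wish, whose flow satisfies $\phi_1(N_2)\cap N_2=\emptyset$. For small $G$, the formula
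\[ (x,y)\mapsto\Big(\phi_{t(y)}(x),\ y,\ -G_{t(y)}\big(\phi_{t(y)}(x)\big)\,dt_y\Big) \]
embeds $N_2\times S^k$ into $W_2\times D^*S^k$. Its composition with the immersion into $W_2\times B$ is still injective, because the first component lies in $N_2$ over $U_0$ and in $\phi_1(N_2)$ over $U_1$. Let $N$ be the image.

By Cartan's formula, $\phi_t^*\lambda_2=\lambda_2+dS_t$, where $S_0=0$ and
\[ \partial_tS_t=(\lambda_2(X_{G_t})-G_t)\circ\phi_t. \]
Therefore the pull-back of $\lambda_2+\lambda_{\rm can}$ to $N_2\times S^k$ is
\[ \lambda_2|_{N_2}+d\big(S_{t(y)}(x)\big). \]
In particular $\omega|_N$ has rank $2m$. Since $\dim N=n+m$, its kernel has dimension $n-m$, which is the codimension of $N$. So $N$ is coisotropic. Finally, $\lambda_0|_N$ differs by an exact form from $\lambda_2|_{N_2}$, which has no zeros and vanishes on the leaves.
\end{proof}

\section{Consequences of exactness}\label{sec-cons}

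Take $\lambda_0$ to be the radial primitive, whose Liouville flow is $x\mapsto e^{t/2}x$. Let $N$ be a closed exact coisotropic submanifold, and extend $S$ to a compactly supported function on $\R^{2n}$. Put $\lambda=\lambda_0-dS$, and define $Z$ by $i_Z\omega=\lambda$. The vector field $Z$ is radial outside a compact set, so its flow $Z^t$ is complete. It is tangent to $N$, because $\omega(Z,\cdot)$ vanishes on $TN^{\perp_\omega}$.

\begin{proof}[Proof of Corollary \ref{squeeze}]
We have just proved (1). The maps $x\mapsto e^{t/2}Z^{-t}(x)$ form a symplectic isotopy, which is compactly supported for bounded $t$ and hence Hamiltonian. It carries $N$ to $e^{t/2}N$, which proves (2).

For (3), let $U$ be the open $\ep$-neighborhood of the given compact set. By (2) and a cut-off translation, we may assume that $N\subset U$. Since $U$ is connected, an element of $\Ham_c(U)$ sends finitely many points of $N$ onto an $\ep$-net of the compact set. The image of $N$ is then within Hausdorff distance $\ep$ of it.
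\end{proof}

\begin{proof}[Proof of Theorem \ref{contact}]
Let $N$ be as in Theorem \ref{main}, let $\alpha_0=dz+\lambda_0$, and put
\[ Y=\{(x,-S(x))\,|\,x\in N\}. \]
Property (1) is clear. The form $\alpha_0|_Y=\lambda|_N$ has no zeros, so $Y$ is transverse to $\xi=\ker\alpha_0$. The projection to $\R^{2n}$ identifies $TY\cap\xi$ with $TN\cap\ker\lambda$. The symplectic complement of this subspace is $TN^{\perp_\omega}+\R Z$, which is contained in $TN\cap\ker\lambda$. So $Y$ is contact coisotropic.

For (2) we use the rescaling argument behind Sikorav's example in Section 4 of \cite{Che00}. Every translation of $\R^{2n}$ lifts to a diffeomorphism preserving $\alpha_0$. Cutting off such a lift, we get a compactly supported contact Hamiltonian $H$ whose time-one map $\phi$ carries $Y$ to a submanifold $Y'$ lying over a translate $N'$ disjoint from $N$. Choose the extension $S$ so that $Y\cup Y'\subset\{z=-S\}$. Then $Z$ is tangent to both $N$ and $N'$. In the coordinate $z'=z+S$ we have $\alpha_0=dz'+\lambda$. So the flow
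\[ \zeta_t(x,z')=(Z^t(x),\,e^tz') \]
preserves $Y$ and $Y'$, and satisfies $\zeta_t^*\alpha_0=e^t\alpha_0$.

The contactomorphism $\zeta_{-t}\phi\zeta_t$ maps $Y$ to $Y'$ and is generated by $e^{-t}H\circ\zeta_t$. For $t\geq0$ these Hamiltonians are supported in one compact set. By Darboux's theorem and a contact dilation, a neighborhood of this set embeds in $M$, and the ratio $\alpha/\alpha_0$ is bounded on the set. Letting $t\to\infty$, we get $\delta_\alpha(Y,\phi(Y))=0$.

The rigid locus $R_Y$ consists of the points of $Y$ which are mapped into $Y$ by every $\psi$ with $\delta_\alpha(Y,\psi(Y))=0$. Since $\phi(Y)\cap Y=\emptyset$, it is empty. By Proposition 1.9 in \cite{RZ20}, an empty rigid locus implies $\delta_\alpha\equiv0$.
\end{proof}

\begin{remark}
The same rescaling in $\R^{2n}$ shows that a closed exact coisotropic submanifold is at Chekanov-Hofer distance zero from each of its disjoint Hamiltonian images. This should be compared with Question 1.1 in \cite{Gin07} and Conjecture 1.2 in \cite{Ush14}, and with the lower bounds for stable submanifolds in \cite{Gin07,Ker08,Ush11}.
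\end{remark}

Our construction uses a transversal of dimension at least four and leaves of large dimension, so it says nothing about the following cases.

\begin{question}
Does $\R^{2n}$ contain a closed exact coisotropic submanifold of dimension $n+1$? Does it contain one of codimension $2$?
\end{question}

\end{document}
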